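\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\J}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\II}{\mathrm{II}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\setminus}{\smallsetminus}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}

\title[Decomposition into bounded pieces]
{Decomposition into bounded pieces for complex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

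\begin{abstract}
Mikhalkin showed that a smooth hypersurface of degree $d$ in $\cp^{n+1}$ is glued from $d^{n+1}$ pairs-of-pants. His proof needs a tropical degeneration. We show, without any degeneration, that every projective $n$-manifold of volume $v$ is a union of $O(v)$ pieces, each a branched cover of a ball of bounded degree and each meeting a bounded number of others. It also has a decomposition into $O(v)$ handles, each meeting a bounded number of others. All bounds depend only on $n$.

For surfaces we control the monodromy of the pieces as well. It follows that in every dimension the fundamental group has a presentation of length $O(v\log v)$. This is optimal up to the logarithm.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main question}
Let $X$ be a connected complex projective manifold of dimension $n$. We measure its size by the volume $v=A^n$ of a very ample line bundle $A$ such that $A-K_X$ is ample. For a hypersurface of degree $d$ we may take $A=\OO(d)$, so that $v=d^{n+1}$. If $K_X$ is ample we may take $v$ to be $K_X^n$ times a constant depending on $n$.

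Mikhalkin \cite{Mi} asked how to describe a hypersurface as a manifold, and answered by cutting it into $d^{n+1}$ copies of one standard piece. The number of pieces is thus the volume. This suggests a question about all projective manifolds.

\begin{que}
Can every projective $n$-manifold of volume $v$ be assembled from $O(v)$ pieces of bounded complexity, each touching a bounded number of others? How complicated are the gluings?
\end{que}

\subsection{State of knowledge for special classes of manifolds}

\subsubsection{Curves and hypersurfaces}
Here the pair-of-pants decomposition gives a complete answer. The proof in \cite{Mi} moves the hypersurface to a tropical limit. A general $X$ cannot be moved in this way, and may be rigid.

\subsubsection{Non-positive curvature}
For locally symmetric and negatively curved manifolds one uses the thick-thin decomposition and a cover by metric balls. Apart from some low-dimensional exceptions this gives presentations of $\pi_1$ of size linear in the volume, and in many cases homotopy models of linear size. See Gelander \cite{Ge} and Bader, Gelander and Sauer \cite{BGS}. The method needs two-sided curvature bounds.

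\subsubsection{Arbitrary $X$}
Lefschetz pencils bound the number of handles of $X$, and hence its Betti numbers, by the degrees of its polar varieties (cf.\ \cite{Za}). These degrees are $O(v)$. The count says nothing about how the handles are attached. To control the attachments one triangulates $X$ by real algebraic methods. This takes a number of cells which is a high power of the degree, see \cite{BPR} and the recent work of Kweon and Venkatesh \cite{KV}. We know of no better general bound for the length of a presentation of $\pi_1(X)$.

\subsection{Results of the paper}
The precise statements are in Section \ref{results}.

\subsubsection{Decomposition into bounded pieces}
Theorem \ref{dec} answers the first half of the question in two senses. Holomorphically, the pieces are branched covers of a ball of bounded degree. Smoothly, they are handles.

\subsubsection{Surfaces and fundamental groups}
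For $n=2$ the pieces can be chosen to fiber over a disc, with monodromy taken from a finite list up to the exponents of finitely many Dehn twists (Theorem \ref{surf}). The exponents are polynomial in $v$. We deduce that in every dimension $\pi_1(X)$ has a presentation of length $O(v\log v)$ (Theorem \ref{group}).

\subsubsection{A substitute for the tropical limit}
Instead of moving $X$ we move the Fubini--Study metric. Theorem \ref{emb} gives an embedding in which every ball of radius $\pi/4$ contains only a bounded amount of the volume and curvature of $X$. The idea of spreading the volume by minimizing an energy comes from the theory of balanced embeddings \cite{Zh,Do}. The link between their existence and Lech's inequality \cite{Le} is due to Mumford \cite{Mu}. What we need is a global form of that inequality with a constant independent of $X$. This is Proposition \ref{lech}.

\subsubsection{What is not proved}
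Our pieces are less explicit than pairs-of-pants. We do not obtain a triangulation with $O(v)$ simplices. For $n\ge3$ we control the gluings only as far as $\pi_1$ is concerned. We do not know whether the logarithm in Theorem \ref{group} is necessary.

\section{Preliminaries}

\subsection{Polarized manifolds}
\begin{defn}
A \emph{polarized manifold} is a pair $(X,A)$, where $X$ is a connected projective $n$-manifold, $A$ is very ample and $A-K_X$ is ample. Its \emph{volume} is $v=A^n$. We assume $v\ge2$.
\end{defn}

If $L$ is any very ample bundle then $A=K_X+(n+2)L$ has both positivity properties. We call a quantity \emph{bounded} if it is bounded in terms of $n$ alone. The letters $C,c$ denote positive constants depending only on $n$, while $C_X$ may depend on $X$.

Put
$$R_j=H^0(X,jA),\qquad m=n+1,\qquad D=(n+3)A-K_X.$$
For an ideal sheaf $I$ let $h_I(j)$ be the codimension of $H^0(I\otimes jA)$ in $R_j$.

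\begin{prop}\label{growth}
The bundle $D$ is globally generated. For $j\ge m$ we have $h_I(j+1)\le(n+1)h_I(j)$. Also $v\le C\dim R_m$.
\end{prop}
\begin{proof}
We have $D-iA=K_X+(n+1-i)A+2(A-K_X)$. By Kodaira vanishing $D$ is $0$-regular, hence globally generated.

Let $S\subset R_1$ be a base point free subspace of dimension $n+1$. Positive multiples of $A$ have no higher cohomology, so the Koszul complex gives $R_{j+1}=S\cdot R_j$ for $j\ge m$. This proves the second claim. Applied to $I=0$, it bounds $n+1$ consecutive values of the polynomial $\chi(jA)$ by $C\dim R_m$. Its leading coefficient $v/n!$ is then bounded in the same way.
\end{proof}

\subsection{The Monge--Amp\`ere energy}
Write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For a K\"ahler form $\theta$ and a smooth function $\varphi$ with $\theta+dd^c\varphi\ge0$ set
$$E_\theta(\varphi)=\frac1{n+1}\sum_{j=0}^n\int_X\varphi\,(\theta+dd^c\varphi)^j\wedge\theta^{n-j}.$$
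Its derivative is $\int\dot\varphi\,(\theta+dd^c\varphi)^n$. We use the following consequences of these two formulas.
\begin{itemize}
\item[(E1)] $E_\theta$ is increasing in $\varphi$.
\item[(E2)] $E_{\theta+dd^c\rho}(\varphi)=E_\theta(\varphi+\rho)-E_\theta(\rho)$. In particular, replacing $\theta$ by a cohomologous form changes the energy by an amount bounded independently of $\varphi$.
\item[(E3)] If $\varphi\le0$ and $\eta$ is K\"ahler then $E_{\theta+\eta}(\varphi)\le E_\theta(\varphi)$.
\end{itemize}

Let $s=(s_i)$ be a basis of $R_m$ and $\omega_0=dd^c\log|s|^2$. For a Hermitian matrix $T\ge0$ put
$$\varphi_T=\log\bigl(|e^{-T}s|^2/|s|^2\bigr)\le0 .$$
The function $t\mapsto E_{\omega_0}(\varphi_{tT})$ is convex. Suppose that $T$ is diagonal with integer entries $\lambda_i$. Give $s_i$ the weight $\lambda_i$, and let $w_k$ be the least total weight of a basis of $R_{km}$ made of monomials in the $s_i$. Then
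\begin{equation}\label{slope}
\lim_{t\to\infty}\frac{E_{\omega_0}(\varphi_{tT})}{t}=-2\lim_{k\to\infty}\frac{n!\,w_k}{k^{n+1}} .
\end{equation}
Both sides compute the Chow weight, see \cite[Proposition 2.11]{Mu} and \cite{Zh,PS}; cf.\ also \cite{BHJ}.

\subsection{Moderate submanifolds}
Let $X\subset\cp^N$ be a submanifold and let $z_0\in\C^{N+1}$ be a unit vector over $x\in X$. We use the affine coordinate $w=z/\langle z,z_0\rangle-z_0\in z_0^\perp$. Then $|w|$ is the tangent of the Fubini--Study distance to $x$. Put
$$X_x(r)=X\cap\{|w|<r\},\qquad X_x=X_x(1).$$
We give $X_x$ the Euclidean metric. Let $\II$ be its second fundamental form, and let $\gamma_1,\dots,\gamma_n$ be the eigenvalues of the Hermitian form $\xi\mapsto\|\II(\xi,\cdot)\|^2$ (Hilbert--Schmidt norm).

\begin{defn}
The submanifold $X$ is \emph{$C$-moderate} if for every $x\in X$
$$\int_{X_x}(1+\gamma_1)\cdots(1+\gamma_n)\,d\vol\le C.$$
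\end{defn}

The dimension $N$ will be large, and no constant may depend on it. This is true of the monotonicity formula for minimal submanifolds. It says that on a complex $k$-dimensional submanifold of Euclidean space, a ball of radius $r$ which does not reach the boundary has volume at least $c_kr^{2k}$. This holds for extrinsic and for intrinsic balls, and we call it \emph{Lelong's inequality}. Likewise a non-negative plurisubharmonic function is at most $C_kr^{-2k}$ times its integral over the extrinsic ball of radius $r$.

A \emph{$\delta$-net} is a maximal $\delta$-separated subset of $X$ for the intrinsic Fubini--Study distance. Diameters, on the other hand, are measured in $\cp^N$.

\begin{lem}\label{net}
Let $X$ be $C$-moderate of degree at most $Cv$. Then a $\delta$-net has at most $C_\delta v$ points, of which at most $C_\delta$ lie in any $X_x(0.9)$. Each of the sets $X_p(1/3)$, with $p$ in the net, meets at most $C_\delta$ others.
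\end{lem}
\begin{proof}
Apply Lelong's inequality to small disjoint intrinsic balls around the points of the net. If $X_p(1/3)$ meets $X_q(1/3)$ then $q\in X_p(3/4)$.
\end{proof}

\subsection{Gaussian functions}
A \emph{Gaussian form} is a random complex linear form $\ell$ on a Hermitian space, with the standard Gaussian distribution. Thus $\mathbb E|\ell(w)|^2=|w|^2$.

We use the Kac--Rice formula \cite[Chapter 6]{AW}. Let $G$ be a smooth Gaussian section of a bundle whose rank equals the dimension of the base. Suppose that $G$ ranges over a finite-dimensional affine space and that each $G(y)$ has a density $p_y$. By Sard's theorem the zeros of $G$ are almost surely non-degenerate. Their expected number is
$$\int p_y(0)\;\mathbb E\bigl(|\det dG(y)|\ \big|\ G(y)=0\bigr)\,dy.$$
Consider a square matrix $Q$ of bounded size with jointly Gaussian entries. If the entries of the $i$th row have mean and standard deviation at most $a_i$ in absolute value, then H\"older's inequality gives
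\begin{equation}\label{det}
\mathbb E|\det Q|\le C\prod a_i .
\end{equation}

\subsection{Tame sets}
\begin{defn}
A semialgebraic set in a space of bounded dimension is \emph{tame} if it is described by at most $v^C$ real polynomials of degree at most $v^C$. A map is tame if its graph is.
\end{defn}

The following facts come from cylindrical decomposition in fixed dimension \cite{BPR}. Tameness survives a bounded number of Boolean operations, products, projections and closures. A tame set has at most $v^C$ connected components, and they are tame. Any two points of a connected tame set are joined in it by a tame arc.

\subsection{Moduli of curves}
Let $\M=\M_{p,q}$ be the moduli space of curves of genus $p$ with $q>2p+2$ marked points, where $p$ and $q$ are bounded. Such curves have no automorphisms, so $\M$ carries a universal curve. Fix a projective embedding of the coarse Deligne--Mumford compactification $\overline\M$, and use the induced metric.

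The differentials of the plumbing coordinates are quadratic differentials of bounded $L^1$-norm \cite{Ma}. Hence our metric is at most $C$ times the Teichm\"uller metric, which is the Kobayashi metric \cite{Ro}. Therefore \emph{every holomorphic map from a hyperbolic Riemann surface to $\M$ is $C$-Lipschitz}. This Schwarz lemma is the basis of the finiteness theorem for families of curves in \cite{IS}.

Cover $\overline\M$ by finitely many semialgebraic open sets $O$, each inside a plumbing neighborhood. Let $\epsilon_0$ be a Lebesgue number for these covers, for all $(p,q)$ under consideration. Fix a semialgebraic triangulation of $\overline\M$ compatible with the boundary and with the sets $O$. Over each open simplex in $\M$ choose a continuous \emph{marking}, i.e.\ an identification of the curve with a model surface up to isotopy. Every path in $\M$ now defines a mapping class.

\begin{defn}
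Let $\Psi$ be a tame continuous map to $\M$. A path in its domain is \emph{short} for $\Psi$ if it consists of a bounded number of tame arcs, each with image of diameter less than $\epsilon_0$.
\end{defn}

\begin{lem}\label{twist}
The mapping class of a short path is a product of a bounded number of powers of Dehn twists from a fixed finite list. The exponents are at most $v^C$ in absolute value.
\end{lem}
\begin{proof}
It suffices to treat one tame arc with image in a set $O$. Its image passes from one simplex to another at most $v^C$ times. Each passage contributes one of finitely many classes. So, up to a factor from a finite set on each side, the class is a word of length at most $v^C$ in fixed generators of the monodromy group of a component of $O\cap\M$.

This group has a subgroup of finite index consisting of products of twists along the components of a fixed multicurve. A subgroup of finite index is undistorted, which bounds the exponents. The finitely many remaining factors are products of Dehn twists.
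\end{proof}

\begin{lem}\label{graph}
Let $\Delta_r\subset\C$ be the disc of radius $r$ and $\Delta=\Delta_1$. Let $Y$ be a connected Riemann surface and $Y\to\Delta$ a tame proper holomorphic map of bounded degree. Suppose that it has a bounded number of branch values, all in $\Delta_{0.7}$. Let $S\subset Y$ be a set of bounded cardinality, and let $\Psi_i$ be a bounded number of tame holomorphic maps from $Y\setminus S$ to moduli spaces as above.

Then any two points of $Y\setminus S$ over $\Delta_{0.7}$ are vertices of a connected graph in $Y\setminus S$ with a bounded number of edges, all short for every $\Psi_i$. The fundamental group of this graph surjects onto $\pi_1(Y)$, and onto $\pi_1(Y\setminus S)$ if $S$ lies over $\Delta_{0.7}$.
\end{lem}
\begin{proof}
Let $S'\subset\Delta$ consist of the branch values and the image of $S$. Some circle around $0$ of radius greater than $0.9$ has distance at least $c$ from $S'$ and from $\partial\Delta$. Near this circle the hyperbolic density $\varrho$ of $\Delta\setminus S'$ is bounded above and below. The Laplacian of $\log\varrho$ is $\varrho^2$, so the gradient of $\log\varrho$ on the circle is bounded. By Gauss--Bonnet the hyperbolic area inside the circle is bounded.

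By the Schwarz lemma each $\Psi_i$ has bounded area over $\Delta_{0.9}$. Having finite area near $S$, it extends across $S$ as a map to the compactification. Send a point of $\Delta$ to the unordered tuple of the values of $(\Psi_i)_i$ at its preimages. We get a tame holomorphic map $\Theta$ to a symmetric product, from a fixed finite list of projective varieties. Its graph over $\Delta_{0.9}$ has bounded area.

Fix a small $\epsilon$ and cover the product of $\overline\Delta$ and the target by a bounded number of $\epsilon$-balls. Intersect the graph of $\Theta$ with the doubled balls. Keep those components which meet the corresponding $\epsilon$-ball over $\overline\Delta_{0.7}$. Each has area at least $c\epsilon^2$ by Lelong's inequality. Thus $\overline\Delta_{0.7}$ is covered by a bounded number of connected tame open sets on which $\Theta$ varies by at most $4\epsilon$.

Hence any two points of $\Delta_{0.7}$ are joined by a simple arc made of a bounded number of tame arcs with small $\Theta$-image. We add points one at a time, stopping each new arc where it first meets the previous ones. This gives an embedded tree, made of a bounded number of such arcs, through $S'\cap\Delta_{0.7}$ and the images of the two given points.

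The preimage of the tree is a deformation retract of $Y$. If $\epsilon$ is small, the lifts of the arcs have $\Psi_i$-images of diameter less than $\epsilon_0$. Finally, around each point of $S$ on this graph remove a tiny disc and add its boundary circle.
\end{proof}

\section{Statement of the results}\label{results}

In the following theorems $(X,A)$ is a polarized manifold of dimension $n$ and volume $v$. The constant $C$ depends only on $n$.

\begin{thm}\label{dec}
The manifold $X$ has decompositions of the following two kinds.
\begin{itemize}
\item It is covered by at most $Cv$ connected open sets, each meeting at most $C$ others. Each of them has a proper holomorphic map of degree at most $C$ onto the unit ball $\B\subset\C^n$.
\item It is obtained by successively attaching at most $Cv$ handles, each of which meets at most $C$ others.
\end{itemize}
\end{thm}

We do not require the handles to be attached in order of index.

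\begin{thm}\label{surf}
If $n=2$ then $X$ is covered by at most $Cv$ connected open sets $Z$, each meeting at most $C$ others, with holomorphic maps $f:Z\to\Delta$ which have the following properties.
\begin{itemize}
\item The map $f$ has at most $C$ critical points. Over the set $\Delta^\circ$ of regular values it is a fiber bundle whose fiber is a connected open surface of bounded topological type.
\item The group $\pi_1(\Delta^\circ)$ is generated by at most $C$ loops. The monodromy along each of them is a product of at most $C$ powers of Dehn twists from a fixed finite list, with exponents at most $v^C$ in absolute value.
\end{itemize}
\end{thm}

The \emph{length} of a presentation of a group is the number of generators plus the sum of the lengths of the relators.

\begin{thm}\label{group}
The group $\pi_1(X)$ has a presentation of length at most $Cv\log v$.
\end{thm}

If $K_X$ is ample then a multiple of $K_X$ depending only on $n$ is very ample \cite{De}. This gives the following corollary.

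\begin{cor}
If $K_X$ is ample then Theorems \ref{dec}--\ref{group} hold with $v=K_X^n+1$. In particular, if every presentation of $\pi_1(X)$ has length at least $l\ge2$, then $K_X^n\ge c\,l/\log l$.
\end{cor}

All three theorems rest on the next one.

\begin{thm}\label{emb}
There is an embedding $X\subset\cp^N$, given by sections of $(n+2)A$, which is $C$-moderate.
\end{thm}

\section{Some examples}

\subsection{Hypersurfaces}
For a hypersurface of degree $d$, Theorem \ref{dec} gives $O(d^{n+1})$ pieces, as in \cite{Mi}. The total Betti number is asymptotic to $d^{n+1}$. So the number of handles has the right order.

\subsection{Products with a Riemann surface}
Let $X=S\times\cp^{n-1}$, where $S$ has genus $g\ge1$. Take for $A$ the product of a bundle of degree $2g+1$ and $\OO(1)$. Then $v=n(2g+1)$, while $\pi_1(X)$ needs $2g$ generators. So Theorem \ref{group} is optimal up to the logarithm.

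\subsection{Cones, double sheets and necks}
A point of multiplicity $\mu$ on a singular variety forces local volume at least $c\mu$ in every embedding. Thus the proof of Theorem \ref{emb} must use smoothness, even though $X$ may be arbitrarily close to such a variety.

The curve $y^2=t(x^M-2^{-M})$ has bounded area in the unit ball when $t$ is small, but its genus there is about $M/2$. This is why we bound the curvature as well as the volume.

Finally, consider the surface $xy=te^{Mz}$ for small $t$. As $z$ moves along an imaginary segment, the annulus over $z$ is twisted, relative to its ends, a number of times proportional to $M$. Twisting of this kind is the source of the exponents in Theorem \ref{surf}.

\section{Reconstruction of the manifold from a moderate embedding}\label{rec}

In this section $X\subset\cp^N$ is $C$-moderate of degree at most $Cv$. We show that it has both decompositions of Theorem \ref{dec}.

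\subsection{Branched covers of a ball}

\begin{lem}\label{holder}
For a Gaussian form $\ell$ on $z_0^\perp$ we have
$$\mathbb E\sup_{w\ne w'\in X_x(3/4)}\frac{|\ell(w)-\ell(w')|}{|w-w'|^{1/4}}\le C.$$
\end{lem}
\begin{proof}
Let $|w-w'|\le r\le2$. Apply the mean value inequality on the ball of radius $r/8$ around $(w,w')$ in $X_x\times X_x$. It gives
$$|\ell(w-w')|^{8n}\le Cr^{-4n}\iint_{|u-u'|\le2r}|\ell(u-u')|^{8n}.$$
The right side does not depend on $(w,w')$, and its expectation is at most $Cr^{4n}$. So the expected supremum of $|\ell(w-w')|$ over such pairs is at most $Cr^{1/2}$. Now sum over $r=2,1,\frac12,\dots$.
\end{proof}

\begin{prop}\label{chart}
For every $x\in X$ there is a linear map $\pi:z_0^\perp\to\C^n$ with the following properties. Let $U$ be the component of $X_x\cap\pi^{-1}(\B)$ containing $x$.
\begin{itemize}
\item[(a)] We have $U\subset X_x(1/3)$, and $\pi:U\to\B$ is proper of bounded degree.
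\item[(b)] We have $|\pi(w)-\pi(w')|\le C|w-w'|^{1/4}$ on $X_x(3/4)$.
\item[(c)] If $n=2$, the branch divisor of $\pi|_U$ has bounded area. Also, the number of critical points of $\vartheta\circ\pi|_U$ has bounded average over the unit covectors $\vartheta$ on $\C^2$.
\end{itemize}
\end{prop}
We call $(U,\pi)$ a \emph{chart} centered at $x$.
\begin{proof}
Let the components of $\pi$ be independent Gaussian forms, and let $\lambda\le1/24$. We estimate the expectations of several quantities.

If $1/8\le|w|\le1/2$ then $\pi(w)$ has bounded density. Given a value of $\pi(w)$ of norm less than $1$, the entries of $d\pi|_{T_wX}$ have bounded mean and variance. So the part of the graph of $\pi|_{X_x}$ over
$$\{1/8\le|w|\le1/2,\ |\pi|<2\lambda\}$$
has expected volume at most $C\lambda^{2n}$. The expectation of $\int_{X_x}|\det d\pi|^2$ is bounded. So is that of the H\"older constant of $\pi$, by Lemma \ref{holder}.

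Let $n=2$. In local coordinates, unitary invariance gives
$$\mathbb E\log|\det d\pi|^2=\log|\partial_1w\wedge\partial_2w|^2+\mathrm{const}.$$
By the Poincar\'e--Lelong formula the ramification divisor in $X_x$ has expected area at most $C\int(\gamma_1+\gamma_2)\le C$. The Hessian of $\ell|_{X_x}$ is $\ell\circ\II$, which is independent of $\ell|_{TX}$. By the Kac--Rice formula and \eqref{det}, the expected number of critical points of $\vartheta\circ\pi$ is at most $C\int\gamma_1\gamma_2\le C$.

By Markov's inequality we can choose $\pi$ so that each of these quantities is at most ten times its bound. Let $U$ be the component of $\{|\pi|<\lambda\}$ through $x$, and suppose that it reaches $|w|=1/3$. Then $U$ contains at least $1/(12\lambda)$ points whose norms $|w|$ lie in $[1/6,1/3]$ and are $2\lambda$ apart. The balls of radius $\lambda$ around them in the graph are disjoint. By Lelong's inequality their total volume is at least $c\lambda^{2n-1}$. This exceeds $10C\lambda^{2n}$ once $\lambda$ is a small enough constant, a contradiction.

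Thus $U\subset X_x(1/3)$, and $U$ is proper over the ball of radius $\lambda$. The degree is at most $C\lambda^{-2n}\int|\det d\pi|^2$. For $n=2$ the area of the branch divisor is, up to a constant, the integral of $dd^c|\pi|^2$ over the ramification divisor in $U$. Multiply by a cutoff supported in $X_x(1/2)$ and integrate by parts. We get at most $C\sup|\pi|^2$ times the area of the ramification divisor, which is bounded. Finally replace $\pi$ by $\pi/\lambda$.
\end{proof}

\begin{lem}\label{small}
For every $\epsilon>0$ there is $\delta=\delta(\epsilon,n)>0$ with the following property. Let $(U,\pi)$ be a chart, and let $Y\subset X$ be a connected set meeting $U\cap\{|\pi|\le1/2\}$.
\begin{itemize}
\item If $\diam Y<\delta$ then $Y\subset U$ and $\diam\pi(Y)<\epsilon$.
\item If $Y\subset U$ and $\diam\pi(Y)<\delta$ then $\diam Y<\epsilon$.
\end{itemize}
\end{lem}
\begin{proof}
The first claim follows from (b). For the second, let $\ell$ be any linear form of norm one. On $U$ it satisfies a monic equation of bounded degree whose coefficients are bounded holomorphic functions on $\B$. The set of roots is uniformly H\"older continuous on $\frac34\B$. Hence $\ell(Y)$ lies in a bounded number of discs of radius $C\delta^c$. It is connected, so its diameter is at most $C\delta^c$.
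\end{proof}

For small $\delta$ the charts centered at the points of a $\delta$-net cover $X$, by Lemma \ref{small}. By Lemma \ref{net} they form the first decomposition of Theorem \ref{dec}.

\subsection{Handles}

\begin{prop}\label{handles}
The manifold $X$ has a decomposition into at most $Cv$ handles, each meeting at most $C$ others.
\end{prop}
\begin{proof}
Let $\{p_a\}$ be a $\frac1{10}$-net, with affine coordinates $w_a$. Let $\chi_a=\chi(|w_a|^2)\ge0$ be a fixed cutoff, equal to $1$ for $|w_a|\le1/8$ and to $0$ for $|w_a|\ge1/4$. The sets $X_{p_a}(1/8)$ cover $X$. Call the sets $X_{p_a}(1/3)$ \emph{patches}. By Lemma \ref{net} we can color them with a bounded number $J$ of colors so that patches of the same color are disjoint.

Take independent standard real Gaussians $g_a$, independent Gaussian forms $\ell_a$, and a small constant $\sigma$. For $j=0,\dots,J$ put
$$F_j=-\frac12+\eta+\sum_{\mathrm{color}(a)\le j}\chi_a,\qquad
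\eta=\sigma\sum_a\chi_a\cdot\bigl(g_a+\operatorname{Re}\ell_a(w_a)\bigr).$$
Define $F_t$ for $t\in[0,J]$ by linear interpolation. If $|\eta|<1/2$, the sets $X^t=\{F_t\ge0\}$ grow from the empty set to $X$.

An \emph{event} is a pair $(y,t)$ with $F_t(y)=0$ and $dF_t(y)=0$. We count the events with $y\in X_{p_b}(1/8)$, using the Euclidean metric of $X_{p_b}$. The variables $g_b,\ell_b$ alone make the covariance of $(F_t,dF_t)$ at least $c\sigma^2$. Hence almost surely there are no events at integer times, and all events are non-degenerate. The Jacobian at an event is $\pm\partial_tF_t\cdot\det\operatorname{Hess}F_t$.

The formula for $F_t$ defines a function on the ambient space, and
$$\operatorname{Hess}F_t(\xi,\xi')=D^2F_t(\xi,\xi')+DF_t(\II(\xi,\xi')).$$
The ambient derivatives along unit vectors are Gaussian with bounded mean and variance. This remains true, with a bound depending on $\sigma$, after conditioning on an event. Take a unitary frame $e_i$ of eigenvectors for the $\gamma_i$. The two rows of the Hessian belonging to $e_i$ and $\sqrt{-1}\,e_i$ have size at most $C_\sigma(1+\gamma_i)^{1/2}$. By \eqref{det}, the Kac--Rice formula and moderateness, the expected number of events in any patch is at most $C_\sigma$.

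Call $a$ \emph{bad} if the $a$th term of $\eta$ somewhere exceeds a small constant in absolute value, or if the $a$th patch contains more than $\Lambda$ events. The small constant is chosen so that $|\eta|<1/2$ when no index is bad. Choose $\sigma$ small, using Lemma \ref{holder}, and then $\Lambda$ large. This makes the probability that $a$ is bad as small as we wish. Whether $a$ is bad depends only on the variables of the neighboring patches. By the Lov\'asz local lemma \cite{AS} there is an outcome with no bad index. Fix one.

For $j-1\le t\le j$ the function $F_t$ changes only inside the patches of color $j$, and $\partial_tF_t>0$ at each event. So $X^j$ is diffeomorphic to $X^{j-1}$ with one handle attached for each event. The diffeomorphism is the identity outside these disjoint patches and respects each of them.

There are at most $Cv$ events in all. A handle is created inside one patch and is moved in at most $J$ later stages. It therefore ends up inside the union of the patches at most $J$ adjacencies away. So it meets a bounded number of other handles.
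\end{proof}

\section{Proof of the main theorems}

\subsection{A global Lech inequality}
Let $W\subset R_m$ be a non-zero subspace with base ideal $I$. On a log resolution $Y\to X$ write $I\OO_Y=\OO(-F_I)$, and put
$$\vol W=(mA-F_I)^n.$$
For $W=0$ put $\vol W=0$.

\begin{prop}\label{lech}
We have $m^nv-\vol W\le C\codim W$.
\end{prop}

Riemann--Roch computes the left side from the powers of $I$, but the hypothesis concerns only $I$ itself. We therefore construct an approximate root of $I$. The use of subadditivity for this purpose follows Ein, Lazarsfeld and Smith \cite{ELS}. We refer to \cite[Chapter 9]{La} for multiplier ideals.

\begin{proof}
Write $h=\codim W$. The case $W=0$ is Proposition \ref{growth}. Otherwise that proposition gives $h_I(j)\le Ch$ for all bounded $j\ge m$.

\emph{Step 1: thickening the ideal.} Let $\hat X$ be the total space of $-A$ minus the zero section. Then $R_j$ is the space of homogeneous functions of degree $j$ on $\hat X$. For $t_1,\dots,t_n\in R_1$ and $\theta\in H^0(D)$, the formula
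$$g\mapsto\theta\cdot dt_1\wedge\dots\wedge dt_n\wedge dg$$
defines a vector field on $\hat X$ which maps $R_j$ to $R_{j+2n+3}$. These fields span $T\hat X$ everywhere, because $A$ is very ample and $D$ is globally generated. They are sections of a bundle of rank $n+1$ on $X$. So $2n+1$ general combinations $\xi_i$ of them already span.

Put $k=2n^2-1$ and
$$W'=\{g\in R_m\ |\ \xi_{i_1}\cdots\xi_{i_l}\,g\in I\ \text{ for all } 0\le l\le k \text{ and all } i_1,\dots,i_l\}.$$
Then $\codim W'\le Ch$. In local coordinates, all derivatives of order at most $k$ of an element of $W'$ lie in $I$. If $W'=0$ we are done by Proposition \ref{growth}. Otherwise let $\fb$ be the base ideal of $W'$. We have $h_\fb(j)\le Ch$ for bounded $j\ge m$.

\emph{Step 2: taking a root.} Let $\fa=\J(\fb^{1/n})$. By subadditivity, which holds because $X$ is smooth,
\begin{equation}\label{sub}
\fb\subset\J(\fb)\subset\fa^n\subset\fa^s\subset\J(\fa^s)\qquad(0\le s\le n).
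\end{equation}
By Nadel vanishing and regularity, $\fa\otimes(K_X+(m+n+1)A)$ is globally generated. Tensoring with $D$, we see that so is $\fa\otimes aA$, where $a=m+2n+4$.

We compare $\fa$ with $I$. Let $f$ be a local section of $\fa$, so that $|f|^2|\fb|^{-2/n}$ is integrable. Let $x$ be a nearby point where $\delta=|I|(x)$ is small and positive. By Taylor's formula $|\fb|\le C_X\delta$ on the ball of radius $r=\delta^{1/(k+1)}$ around $x$. The mean value inequality on this ball gives
$$|f(x)|^2\le\mathrm{const}\cdot r^{-2n}\delta^{2/n}=\mathrm{const}\cdot\delta^{1/n}.$$
Choose $Y$ to resolve $\fa$ as well, with $\fa\OO_Y=\OO(-F)$. The last estimate says that
\begin{equation}\label{root}
F_I\le2nF.
\end{equation}

\emph{Step 3: Riemann--Roch.} Consider the polynomial
$$P(j,s)=\chi(X,K_X+jA)-\chi(Y,K_Y+jA-sF),$$
of degree at most $n$. The divisor $aA-F$ is nef. For integers $s\ge0$ and $j>sa$, Kawamata--Viehweg vanishing shows that $P(j,s)$ is the codimension of $H^0((K_X+jA)\otimes\J(\fa^s))$ in $H^0(K_X+jA)$.

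Fix $n+1$ sections generating $D$. A section of $K_X+jA$ lies in $\fb$ exactly when its products with these sections do. By \eqref{sub},
$$0\le P(j,s)\le(n+1)\,h_\fb(j+n+3)\le Ch$$
for $0\le s\le n$ and $na<j\le na+n+1$. These values determine $P$, so all its coefficients are at most $Ch$ in absolute value. Its part of degree $n$, evaluated at $(a,1)$, gives
$$(aA)^n-(aA-F)^n\le Ch.$$

For $e\ge m$ the divisor $eA-F_I$ is nef, and
$$(eA)^n-(eA-F_I)^n=\sum_{i=0}^{n-1}F_I\cdot(eA)^i\cdot(eA-F_I)^{n-1-i}$$
is non-decreasing in $e$. Take $e=2na$. By \eqref{root} we have $(eA-F_I)^n\ge(eA-2nF)^n$, since both divisors are nef. Hence
$$m^nv-\vol W\le(2n)^n\bigl((aA)^n-(aA-F)^n\bigr)\le Ch.\qedhere$$
\end{proof}

\begin{cor}\label{energy}
For every $T\ge0$ we have $E_{\omega_0}(\varphi_T)\ge-C\tr T-C_X$.
\end{cor}
\begin{proof}
Suppose first that $T$ has integer eigenvalues $\lambda_i$. After a unitary change of basis it is diagonal. For an integer $\lambda\ge0$ let $W_\lambda$ be spanned by the $s_i$ with $\lambda_i\le\lambda$.

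Fix a large $k_0$. If $\vol W_\lambda>0$ then $W_\lambda$ defines a generically finite map, say of degree $d$. The space $R_m^{k_0}$ contains $d$ sections which are independent over the function field of its image. Therefore, in all cases,
$$\dim\bigl(W_\lambda^{k-k_0}R_m^{k_0}\bigr)\ge\vol W_\lambda\cdot k^n/n!-O(k^{n-1}).$$
This space is spanned by monomials of weight at most $k\lambda+O(1)$.

The number $w_k$ is the sum, over the integers $\mu\ge0$, of the codimensions of the spans of the monomials of weight at most $\mu$. By Proposition \ref{lech},
$$\lim\frac{n!\,w_k}{k^{n+1}}\le\sum_{\lambda\ge0}(m^nv-\vol W_\lambda)\le C\sum_{\lambda\ge0}\codim W_\lambda=C\tr T.$$
So the slope \eqref{slope} is at least $-2C\tr T$. By scaling and continuity in the eigenvalues this holds for all $T\ge0$.

The function $E_{\omega_0}(\varphi_T)+(2C+1)\tr T$ vanishes at $0$. On each ray it is convex and eventually positive. The set of rays is compact, so the function is positive outside a compact set. Hence it is bounded below.
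\end{proof}

\subsection{Proof of Theorems \ref{emb} and \ref{dec}}
Let $u$ be a basis of $R_1$. For $T\ge0$ embed $X$ by the sections $z_T=u\otimes e^{-T}s$ of $L=(m+1)A=(n+2)A$. In local coordinates put
$$\mathcal W(z)=z\wedge\partial_1z\wedge\dots\wedge\partial_nz.$$
The K\"ahler form
$$\Omega_T=dd^c\log|z_T|^2+dd^c\log|\mathcal W(z_T)|^2$$
is the sum of the Fubini--Study form and of the form induced by the projective Gauss map. Its class is $K_X+(n+2)L$. We have $\Omega_T=\Omega_0+dd^c\psi_T$, where
$$\psi_T=\log\frac{|z_T|^2\,|\mathcal W(z_T)|^2}{|z_0|^2\,|\mathcal W(z_0)|^2}.$$
(In this formula $z_0$ means $z_T$ for $T=0$.)

\begin{lem}\label{proper}
We have $E_{\Omega_0}(\psi_T)\ge-C_1\tr T-C_X$, with $C_1>0$ bounded.
\end{lem}
\begin{proof}
Fix $x\in X$. Contract the second factor of $z_T$ with the unit covector dual to $e^{-T}s(x)$. This does not increase norms, and it turns $z_T$ into $\varsigma u$ for a function $\varsigma$. Since $\mathcal W(\varsigma u)=\varsigma^{n+1}\mathcal W(u)$, we get $|\mathcal W(z_T)|\ge|e^{-T}s|^{n+1}|\mathcal W(u)|$ at $x$. Hence
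$$\psi_T\ge(n+2)\varphi_T-C_X.$$

Choose K\"ahler forms $\eta$ and $\eta'$ in the ample classes $K_X+(n+2)A$ and $A-K_X$. Then $\theta=(n+2)\omega_0+\eta$ is cohomologous to $\Omega_0$. Also $\theta+\eta'$ is cohomologous to $b\omega_0$, where $b=n+2+(n+3)/m$. By (E1)--(E3), up to additive constants $C_X$,
$$E_{\Omega_0}(\psi_T)\ge E_\theta((n+2)\varphi_T)\ge E_{b\omega_0}((n+2)\varphi_T)\ge E_{b\omega_0}(b\varphi_T).$$
The last term equals $b^{n+1}E_{\omega_0}(\varphi_T)$. Apply Corollary \ref{energy}.
\end{proof}

The function $\psi_T$ depends only on the Hermitian form $H=e^{-2T}$. By the lemma,
$$\mathcal F(H)=E_{\Omega_0}(\psi_T)-C_1\log\det H\ge C_1\tr T-C_X.$$
So $\mathcal F$ attains its minimum on the set $0<H\le1$. Take $T$ at a minimum and write $s'=e^{-T}s$.

For a unit vector $e$ and small $\epsilon>0$, replace the form $|s'|^2$ by $|s'|^2-\epsilon|\langle s',e\rangle|^2$. The new form is smaller, so it still satisfies $H\le1$. At $\epsilon=0$ the derivative of $-\log\det H$ is $1$. The norm of $\mathcal W(z_T)$ does not increase. Since the derivative of $\mathcal F$ is non-negative,
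$$\int_X\frac{|\langle s',e\rangle|^2}{|s'|^2}\,\Omega_T^n\le C_1.$$
Given $x$, take $e$ proportional to $s'(x)$. On $X_x$ the angle between $z_T$ and $z_T(x)$ is less than $\pi/4$. So is the angle between $s'$ and $e$. Hence $\int_{X_x}\Omega_T^n\le2C_1$.

On $X_x$ the Euclidean and Fubini--Study metrics are comparable. The form $\|\II(\xi,\cdot)\|^2$ is the metric induced by the affine Gauss map. This map is obtained from the projective one by intersecting an $(n+1)$-plane in $\C^{N+1}$ with the hyperplane $z_T(x)^\perp$. On $X_x$ the plane contains a vector at angle at least $\pi/4$ from the hyperplane, so the intersection map has bounded derivative. Therefore $\prod(1+\gamma_i)\,d\vol\le C\,\Omega_T^n$ on $X_x$.

This proves Theorem \ref{emb}. The degree of the embedding is $(n+2)^nv$, so Theorem \ref{dec} follows from Section \ref{rec}. \qed

\subsection{Boxes}
From now until the end of the paper $n=2$, except where stated, and $X$ is embedded as in Theorem \ref{emb}.

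\begin{defn}
Let $(U,\pi)$ be a chart centered at $x$. Let $(u_1,u_2)$ be unitary coordinates on $\C^2$, and let $a,b\in[1/\kappa,1/4]$. Put $f=u_1\circ\pi/a$ and $g=u_2\circ\pi/b$. The component $Z$ of $\{|f|<1,\ |g|<1\}$ through $x$ is a \emph{$\kappa$-box} if
\begin{itemize}
\item the map $(f,g):Z\to\Delta^2$ is unramified where $|g|\ge1/2$;
\item $f$ has at most $\kappa$ critical points in $Z$, all with $|f|<1/2$.
\end{itemize}
We write $Z(t)=Z\cap\{|f|<t,\ |g|<t\}$.
\end{defn}

\begin{lem}\label{box}
{\rm(a)} There is a constant $\kappa_1$ such that every point of $X$ is the center of a $\kappa_1$-box.

{\rm(b)} For all $r>0$ and $k$ there is a constant $\kappa_2$ with the following property. Let $Z_1,\dots,Z_k$ be $\kappa_1$-boxes with coordinates $(f_i,g_i)$, and let $x\in\bigcap Z_i(0.9)$. Then $x$ is the center of a $\kappa_2$-box $V\subset\bigcap Z_i$ of diameter less than $r$ such that each $f_i$ takes each value at most $\kappa_2$ times on each curve $f=\mathrm{const}$ and on each curve $g=\mathrm{const}$ of $V$.
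\end{lem}
\begin{proof}
Suppose that there is a sequence of counterexamples, one for each $\kappa=1,2,\dots$. We find coordinates and radii $a,b$ which work along a subsequence.

(a) The branch divisors have bounded area in $\B$. By Bishop's theorem \cite{Ch} a subsequence converges to a divisor $\Sigma$. Choose the coordinates so that the line $u_1=0$ is not contained in $\Sigma$. By Proposition \ref{chart}(c) and Fatou's lemma, for almost every such choice the number of critical points of $u_1\circ\pi$ is bounded along a subsequence. We may assume that the critical values converge.

Choose $b$ so that $\Sigma$ meets the disc $\{u_1=0,\ |u_2|\le b\}$ at most in the origin. Then choose $a$ so that $\Sigma$ misses $\{|u_1|\le a,\ b/2\le|u_2|\le b\}$, and so that no non-zero limit of critical values has modulus at most $a$. These choices work for all late terms. Note that $a$ and $b$ can be taken arbitrarily small.

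(b) By Lemma \ref{small}, small radii give diameter less than $r$. Let $Z_i'$ be the component through $x$ of the preimage of a small bidisc around $(f_i,g_i)(x)$. Let $U'$ be the component through $x$ of $\pi^{-1}(\rho\B)$. By Lemma \ref{small} we can fix the two radii so that $Z_i'\subset U$, and so that $U'$ lies in the part of $Z_i'$ over the bidisc of half the size. Put
$$Q_i(y,u)=\prod_{z\in U',\ \pi(z)=u}(y-f_i(z)),\qquad u\in\rho\B,$$
with multiplicities. Along a subsequence these polynomials converge to $Q_i^\infty$.

We claim that $Q_i^\infty(y,\cdot)$ is not identically zero for any $y$. On $Z_i'$ each coordinate of $\pi$ satisfies a monic equation of bounded degree, whose coefficients are bounded holomorphic functions of $(f_i,g_i)$. Let $P_1,P_2$ be the limits of these equations. If $Q_i^\infty(y,\cdot)\equiv0$, then every $u\in\rho\B$ satisfies $P_1(u_1;y,y')=P_2(u_2;y,y')=0$ for some $y'$. The solutions $(u,y')$ form a curve, whose projection cannot fill a ball. This proves the claim.

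Choose the coordinates in (a) so that, in addition, for each of the finitely many roots $y_0$ of $Q_i^\infty(\cdot,0)$ the function $Q_i^\infty(y_0,\cdot)$ vanishes identically on neither axis. Consider the late terms of the sequence. For $y$ near such a root, Rouch\'e's theorem bounds the number of zeros of $Q_i(y,\cdot)$ near the origin on each line parallel to an axis. For all other $y$ there are no zeros near the origin. So any small enough $a,b$ from (a) work.
\end{proof}

\subsection{Proof of Theorem \ref{surf}}
Let $Z$ be a $\kappa$-box with $\kappa$ bounded. Over $\Delta\times\{1/2<|g|<1\}$ it is an unramified cover. Each component of this cover is a product of $\Delta$ and an annulus on which $g$ is a power of the coordinate. We extend these annuli out to $g=\infty$. This gives a smooth surface $\hat Z$, finite over $\Delta\times\cp^1$. Let $Z^\sharp\subset\hat Z$ be the part where $g\ne\infty$. It retracts by deformation into $Z$.

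The map $f:\hat Z\to\Delta$ is proper and has a section, so its fibers are connected. The branch divisor has bounded area and is proper over $\Delta$, so it has bounded degree over $\Delta$. By Riemann--Hurwitz the genus $p$ of the regular fibers is bounded.

On each fiber mark the points where $g=\infty$, and the points where $g=2,3,\dots,2p+5$. We call the latter \emph{finite marks}. All marks form disjoint sections over $\Delta$. Put $Z^\circ=Z\cap f^{-1}(\Delta^\circ)$. We obtain holomorphic maps
$$\Phi:\Delta^\circ\to\M_{p,q},\qquad\Psi:Z^\circ\to\M_{p,q+1},$$
where $\Psi(z)$ is the fiber through $z$ with $z$ as an extra mark.

To speak of tame subsets of $X$ we fix an embedding $X\subset\cp^5$ by sections of $A$. The functions $f,g$ are ratios of sections of $4A$. Their joint graph is a surface of degree at most $Cv$, so they are tame, and so is $Z$.

The maps $\Phi$ and $\Psi$ are tame too. Indeed, over the complement $\Delta^*$ of a tame finite subset of $\Delta^\circ$, the number of distinct branch values of $g$ is constant. They define a tame map from $\Delta^*$ to a configuration space. The Hurwitz space of marked covers is a finite unramified algebraic cover of that space, it maps algebraically to $\M_{p,q}$, and it belongs to a fixed finite list. The graph of the classifying map from $\Delta^*$ to the Hurwitz space is a connected component of a tame fiber product. Projecting and taking the closure gives the graph of $\Phi$. For $\Psi$, add the value $g(z)$ to the configuration.

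Apply Lemma \ref{graph} to $Y=\Delta$ and $\Phi$. It shows that $\pi_1(\Delta^\circ)$ is generated by a bounded number of short loops. Lemma \ref{twist} describes their monodromy. By Lemmas \ref{net} and \ref{small}, the $\kappa_1$-boxes centered at the points of a fine enough net cover $X$ as required. \qed

\subsection{The fundamental group of a box}
An element of a free group or groupoid has \emph{cost} at most $k$ if it can be computed from the generators in $k$ steps, each step being a product or an inverse of elements already computed. We call it \emph{cheap} if its cost is at most $C\log v$. A mapping class is cheap if it sends the generators of the fundamental groupoid to cheap elements. Here we delete the marks at infinity, and take the other marks as objects.

By repeated squaring, a power of a fixed Dehn twist with exponent at most $v^C$ is cheap. (Counting twists logarithmically is familiar from \cite{DW}.) A product of a bounded number of cheap classes is cheap, since one computation can be run on the output of another. By Lemma \ref{twist}, \emph{the class of a short path is cheap}.

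Let $\sigma$ be one of the finite marked sections, and let $y_0\in\Delta^\circ\cap\Delta_{0.5}$. Let $\Pi$ be the free fundamental group of the fiber of $Z^\sharp$ over $y_0$, with the generators given by the marking.

\begin{prop}\label{local}
The group $G_Z=\pi_1(Z^\sharp,\sigma(y_0))$ is the quotient of $\Pi$ by a bounded number of cheap relators. Moreover, one can choose paths $\tau_z$ in $Z^\sharp$ from $\sigma(y_0)$ to the points $z\in Z^\circ\cap Z(0.7)$ with the following property. If a path $\alpha$ from $z$ to $z'$ is short for $\Psi$, then $\tau_z\alpha\tau_{z'}^{-1}$ is represented by a cheap element of $\Pi$.
\end{prop}
\begin{proof}
Over $\Delta^\circ$ the surface $Z^\sharp$ is a fiber bundle. Putting back the singular fibers kills the meridians of their components. Each component is a cover of the $g$-line, so it meets a finite marked section transversally. Therefore we kill exactly the loops lying in the finite marked sections.

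It follows that $G_Z$ is the quotient of $\Pi$ by the relations $\gamma(e)=e$. Here $\gamma$ runs over the monodromies of generators of $\pi_1(\Delta^\circ)$, and $e$ runs over the generators of $\Pi$ and over arcs from $\sigma$ to the other finite marks. With short generators of $\pi_1(\Delta^\circ)$ these relators are cheap.

By Lemma \ref{graph} there is a short path $\beta_z$ in $\Delta^\circ$ from $y_0$ to $f(z)$. On the model surface fix an arc $e$ from the mark $\sigma$ to the extra mark. The marking of $\Psi(z)$ turns it into an arc $e_z$ in the fiber through $z$. Put $\tau_z=\sigma(\beta_z)\,e_z$.

The path $e_z\alpha$ is homotopic to $\sigma(f\circ\alpha)\,e'$, where $e'$ is the transport of $e_z$ along $\alpha$. Loops in the section $\sigma$ are contractible in $Z^\sharp$. Hence
$$\tau_z\alpha\tau_{z'}^{-1}\simeq\sigma(\beta_{z'})\,(e'e_{z'}^{-1})\,\sigma(\beta_{z'})^{-1}.$$
The loop $e'e_{z'}^{-1}$ is cheap in the marking of $\Psi(z')$, because $\alpha$ is short. After we forget the extra mark, this marking differs from that of $\Phi(f(z'))$ by one of finitely many classes, since both markings were chosen semialgebraically. Finally, transport back along $\beta_{z'}$ is cheap.
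\end{proof}

\subsection{Proof of Theorem \ref{group}}
The case $n=1$ is clear. If $n>2$, cut $X$ by $n-2$ general members of $|A|$. By the Lefschetz theorem the resulting surface has the same fundamental group. It is polarized by $(n-1)A$, with volume $(n-1)^2v$. So we may assume that $n=2$.

Different boxes are fibered in different directions. We compare them along holomorphic curves in smaller boxes, where the Schwarz lemma applies to all the fibrations at once.

\subsubsection*{Large and small boxes}
The constants below are supplied by Lemma \ref{small}. Choose $\kappa_1$-boxes centered at the points of a net so fine that the sets $Z(0.5)$ cover $X$. Call them \emph{large}. Choose $r$ so that a connected set of diameter less than $10r$ which meets $Z(t)$ lies in $Z(t+0.1)$, for every large $Z$ and $t\le0.6$.

At any point $x$, apply Lemma \ref{box}(b) to the large boxes with $x\in Z(0.9)$. Their number is bounded. Keep the resulting boxes $V$ at the points of a second net, and call them \emph{small}. We take this net so fine, and $\delta<r/10$ so small, that every intrinsic ball of radius $5\delta$ lies in some $V(0.5)$.

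Let $P$ be a third net, such that every point of $X$ is at intrinsic distance less than $\delta$ from $P$. In each small box $V$ choose a base point $o_V$ with $|f|<0.5$ and $g=0.6$. We take all these points in general position. There are at most $Cv$ boxes and points, and each box meets a bounded number of them.

\subsubsection*{The graph}
We define a graph $\Gamma$ with a map to $X$. Its vertices are the points of $P$ and the points $o_V$. Each small box $V$ contributes edges of two kinds.
\begin{itemize}
\item Loops at $o_V$ which generate the fundamental group of its fiber. By Proposition \ref{local} they generate $\pi_1(V)$.
\item For each $p\in P\cap V(0.5)$, a path from $p$ to $o_V$. It runs in the fiber through $p$, and then in the disc $g=0.6$ through $o_V$.
\end{itemize}

These edges can be chosen bounded in number, and short for the map $\Psi$ of every large box $Z$ with $V\subset Z(0.7)$. Indeed, they lie on curves $f=\mathrm{const}$ or $g=0.6$ of $V$. By Lemma \ref{box}(b), such a curve meets the singular fibers of these large boxes in a bounded number of points. So Lemma \ref{graph} applies to it.

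A \emph{step} is a path of length at most $3\delta$ between points of $P$. Every step lies in some $V(0.5)$ and is homotopic in $V$ to a path of edges of $V$. Fix such a representative for each step. Every path between points of $P$ is homotopic, within its $3\delta$-neighborhood, to a chain of steps. In particular $\pi_1(\Gamma)\to\pi_1(X)$ is onto.

For a large box $Z$, consider the small boxes $V$ such that $V(0.5)$ contains a point of $P$ within intrinsic distance $2\delta$ of $Z(0.6)$. They lie in $Z(0.7)$. Let $\Gamma_Z$ be the union of their edges. The inclusion $Z(0.6)\subset Z$ is a homotopy equivalence. Approximating paths in $Z(0.6)$ by chains of steps, we see that $\Gamma_Z$ is connected and that $\pi_1(\Gamma_Z)\to G_Z$ is onto.

\subsubsection*{The complex}
For each large box $Z$ add the following cells to $\Gamma$.
\begin{itemize}
\item The presentation complex of $G_Z$ from Proposition \ref{local}.
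\item An edge $\tau_z$ from its base point to each vertex $z$ of $\Gamma_Z$.
\item For each edge $\alpha$ of $\Gamma_Z$, a $2$-cell equating $\tau_z\alpha\tau_{z'}^{-1}$ with its cheap representative.
\end{itemize}
Call the result $K$. Each large box involves a bounded number of cheap elements. We write each of them out using one new generator and one relator of length at most three for every step of its computation. After collapsing a maximal tree we get a presentation of $\pi_1(K)$ of length at most $Cv\log v$.

It remains to identify this group. Since $\pi_1(\Gamma_Z)\to G_Z$ is onto, we have $\pi_1(K)=\pi_1(\Gamma)/\mathcal N$. Here $\mathcal N$ is normally generated by the loops in the graphs $\Gamma_Z$ which are contractible in $Z$. So $\pi_1(K)$ maps onto $\pi_1(X)$.

Call a loop in $\Gamma$ \emph{local} if the small boxes it uses, together with a null-homotopy of it, lie in a connected set of diameter less than $10r$. Such a set meets some $Z(0.5)$, so it lies in $Z(0.6)$. Hence every local loop belongs to $\mathcal N$.

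Take a loop in $\Gamma$, based in $P$, which is contractible in $X$. It splits at the points of $P$ into paths, each lying in one small box. Each of these differs from a chain of steps by a local loop. So modulo $\mathcal N$ our loop is a chain of steps.

Triangulate a null-homotopy of this chain finely. Join the image of each vertex to a point of $P$ by a path of length less than $\delta$. Every edge of the triangulation then gives a step, and every triangle gives a local loop. The new steps along the boundary differ from the original ones by local loops. Thus our loop is a product of conjugates of local loops, and lies in $\mathcal N$. Hence $\pi_1(K)\cong\pi_1(X)$. \qed

\end{document}
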